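\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Singular solutions beyond the Sobolev exponent]{Classification of singular solutions to the Lane-Emden equation in $\R^N\setminus\{0\}$ beyond the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $-\Delta_pu=u^q$ in $\R^N\setminus\{0\}$, $1<p<N$, with no assumption at the origin or at infinity. Their radial symmetry persists beyond the Sobolev exponent if $p>N/2$, and is lost immediately after it if $p<N/2$. In the first case we classify all solutions up to, and slightly beyond, $q=(N-1)(p-1)/(N-1-p)_+$. In the second case we construct nonradial solutions, which for $p=2$ can be taken with a non-removable singularity.
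\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with positive solutions of the Lane-Emden equation
\begin{equation}\label{LE}
-\Delta_pu=u^q\quad\text{in }\R^N\setminus\{0\},
\end{equation}
where $1<p<N$ and $q>p-1$. The Serrin and Sobolev exponents in dimensions $N$ and $N-1$ will be denoted by
\[
q_0=\frac{N(p-1)}{N-p},\quad q_c=\frac{Np}{N-p}-1,\quad
q_1=\frac{(N-1)(p-1)}{N-1-p},\quad q_2=\frac{(N-1)p}{N-1-p}-1,
\]
with $q_1=q_2=\infty$ if $p\ge N-1$. Note that $q_1>q_c$ if $p>N/2$, and $q_1<q_c$ if $p<N/2$. Solutions exist only for $q>q_0$ (see \cite{BV,SZ}), and one of them is then
\[
U_0=\Lambda|x|^{-\alpha},\qquad \alpha=\frac p{q-p+1},\qquad \Lambda^{q-p+1}=\alpha^{p-1}(N-\alpha q).
\]

Consider first the case $p=2$. For $q\le q_c$ all solutions are known, by the work of Gidas and Spruck \cite{GS} and of Caffarelli, Gidas and Spruck \cite{CGS}. For $q_c<q<q_2$, Bidaut-V\'eron and V\'eron \cite{BVV} described the asymptotics of solutions and Zou \cite{Zou} proved the symmetry of entire ones. Both results assume that $u\le C|x|^{-\alpha}$.

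For general $p$, Serrin and Zou \cite{SZ} excluded entire solutions when $q<q_c$. In this range Esposito, Muglia, Sciunzi and Vuono \cite{EMSV} classified the singular solutions of \eqref{LE} such that $u^{q-p+1}\in L^{N/p}(\R^N\setminus B_R)$. Xu and Yang \cite{XY} then found the behaviour at an isolated singularity, and classified the solutions of \eqref{LE} that are comparable to $|x|^{-\alpha}$. For $q=q_c$ no extra assumption is needed: entire solutions are Aubin-Talenti bubbles by Zhang \cite{Zh}, and solutions with a non-removable singularity are radial by Yang \cite{Y}.

Our purpose is to find out whether a classification free of such assumptions survives above $q_c$. The answer depends on the position of $p$ with respect to $N/2$. The main result is the following.

\begin{thm}\label{main}
Let $u$ be a positive solution of \eqref{LE}.
\begin{enumerate}
\item[(i)] Let $p>N/2$. There is $\bar q=\bar q(N,p)$, with $\bar q>q_1$ if $p<N-1$ and $\bar q=\infty$ if $p\ge N-1$, such that the following holds for $q_c<q<\bar q$. If the singularity is non-removable, then
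\[
u=\Lambda|x|^{-\alpha}.
\]
Otherwise $u$ is, up to translation and scaling, the regular radial solution.
\item[(ii)] Let $1<p<N$ and $q_0<q<q_c$. Then $u=u(r)$, $r=|x|$. Either $u=U_0$, or $u$ is, up to scaling, the solution such that $r^\alpha u\to\Lambda$ as $r\to0$ and $r^{\frac{N-p}{p-1}}u$ has a finite positive limit as $r\to\infty$.
\end{enumerate}
\end{thm}

Part (ii) contains the main theorem of \cite{EMSV}. Together with \cite{Y,Zh}, it shows that every solution is radial about some point when $q\le q_c$. The substance of the theorem is part (i), and our second result says that it has no analogue for $p<N/2$.

\begin{thm}\label{counter}
Let $1<p<N/2$. There is $\eps_0>0$ such that the following holds for every $q\in(q_c,q_c+\eps_0)$.
\begin{enumerate}
\item[(a)] There is a positive solution in $\R^N$ that is periodic in $x_1$ and tends to zero away from the $x_1$-axis. In particular it is not radial about any point.
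\item[(b)] If $p=2$, so that $N\ge5$, then \eqref{LE} has a nonradial positive solution with a non-removable singularity. It is bounded outside $B_1$, and $\int_{B_R}u^{q+1}=O(R)$ as $R\to\infty$.
\end{enumerate}
\end{thm}

Solutions are understood as follows.

\begin{defn}
A solution in an open set $\Omega$ is a positive function $u\in W^{1,p}_{loc}(\Omega)\cap L^\infty_{loc}(\Omega)$ satisfying the equation in the sense of distributions. An isolated singularity is non-removable if $u$ is unbounded near it.
\end{defn}

Local boundedness is automatic for $q\le q_c$, and solutions are of class $C^1$ by \cite{DB,To}. We deduce Theorem \ref{main} from two more general statements. The first is an a priori estimate. A universal pointwise bound is impossible for $q>q_c$, since regular radial solutions concentrate under scaling, but the number of concentration points can be bounded.

\begin{thm}\label{apriori}
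Let $p>N/2$ and $q_c<q<\bar q$. There is $C=C(N,p,q)$ such that, for every solution $u$ in $B_4$, there is a set $F$ of at most $C$ points with
\[
u(x)\le C\dist(x,F)^{-\alpha}\quad\text{in }B_1,\qquad\text{and}\qquad \int_{B_1}u^{q+1}\le C.
\]
\end{thm}

The second replaces the integrability assumption of \cite{EMSV} by a necessary and sufficient condition.

\begin{thm}\label{criterion}
Let $1<p<N$ and $q_0<q<q_2$. A solution of \eqref{LE} is radial about some point if and only if
\[
\liminf_{R\to\infty}\frac1R\int_{B_R\setminus B_1}u^{q+1}=0 .
\]
\end{thm}

To prove symmetry we compare the stress tensor of $u$ with that of its largest symmetric decreasing minorant across a hyperplane. This gives local symmetry in the sense of Brock \cite{Br}, to whom the passage from local symmetry to a decomposition into annuli is also due. In \cite{Br,XY,Y} local symmetry is obtained by continuous Steiner symmetrization. The exponent $q_1$ enters through the universal bound $\int_{B_R}u^q\le CR^{N-\alpha q}$, which is at most linear in $R$ exactly when $q\le q_1$. We turn it into a bound on $\int u^{q+1}$ by a point selection in the spirit of \cite{PQS}, performed on pairs of points. The solutions of Theorem \ref{counter} contain an infinite chain of bubbles. The balance between a slightly supercritical exponent and the interaction of bubbles is known from del Pino, Felmer and Musso \cite{DFM}; for infinite arrays of bubbles see Li, Wei and Xu \cite{LWX}.

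Three questions are not settled here: the supercritical range for $p=N/2$, singular examples for $p\ne2$, and the best value of $\bar q$ when $N/2<p<N-1$. This value lies in $(q_1,q_2]$, since for $q\ge q_2$ there are entire solutions independent of one variable.

The paper is organized in the following way.
\begin{itemize}
\item Section \ref{prelim} collects known facts, and proves a reflection inequality and a symmetry criterion.
\item Section \ref{est} contains the proof of Theorem \ref{apriori}.
\item Section \ref{nonrad} contains the proof of Theorem \ref{counter}.
\item Section \ref{sym} concludes with Theorems \ref{criterion} and \ref{main}.
\end{itemize}

\section{Preliminary estimates}\label{prelim}

We write $A\approx B$ if $A/B$ lies between two positive constants, and we set
\[
\theta=N-\alpha q=N-p-(p-1)\alpha,\qquad d=N-\alpha(q+1)=\theta-\alpha .
\]
The conditions $d>0$, $\theta\le1$ and $d<1$ are equivalent to $q>q_c$, $q\le q_1$ and $q<q_2$, respectively.

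\subsection{Known facts}
We use freely the interior H\"older estimates for the gradient \cite{DB,To}, the Harnack inequality \cite{Se}, and the basic theory of supersolutions \cite{HKM}. In particular, points have zero $p$-capacity. Hence a nonnegative supersolution outside a closed discrete set $S$ extends across $S$ as a $p$-superharmonic function, whose truncations belong to $W^{1,p}_{loc}$.

If $v\ge0$ is $p$-superharmonic in $\R^N$ and $\mu=-\Delta_pv$, then by \cite{KM}
\begin{equation}\label{wolff}
C^{-1}\mathbf W\mu\le v\le C\big(\inf v+\mathbf W\mu\big),\qquad
\mathbf W\mu(x)=\int_0^\infty\Big(\frac{\mu(B_r(x))}{r^{N-p}}\Big)^{\frac1{p-1}}\frac{dr}r .
\end{equation}
Consequently a solution $v$ in $\R^N\setminus S$ satisfies, on every ball $B$ of radius $r$,
\begin{equation}\label{mass}
\int_Bv^q\le Cr^{N-p}\big(\inf_Bv\big)^{p-1},\qquad \inf_Bv\le Cr^{-\alpha},\qquad \int_Bv^q\le Cr^\theta .
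\end{equation}
Here the first inequality implies the other two.

The positive radial solutions on $0<r<\infty$ are known; see \cite{GV,BV} and \cite[Section 3]{BVG}. For $q_0<q<q_c$ they are those listed in Theorem \ref{main}(ii). For $q>q_c$ they are $U_0$ and $U_s(r)=s^{-\alpha}U_1(r/s)$, $s>0$, where $U_1$ is the regular solution with $U_1(0)=1$. In this case
\begin{equation}\label{slow}
\lim_{r\to\infty}r^\alpha U_s(r)=\Lambda,\qquad\text{and so}\qquad U_s(r)\approx(r+s)^{-\alpha}\ \text{ uniformly in }s\ge0 .
\end{equation}

\subsection{A reflection inequality}
In view of Section \ref{nonrad} we allow a more general source. A continuous function $f(x,t)\ge0$ is called \emph{admissible} if it is nondecreasing in $t$, and radial and nonincreasing in $|x|$.

Fix a point $x_0$ and a unit vector $e$ with $x_0\cdot e>0$. We write $x=x_0+ze+y$ with $y\perp e$, so that the origin lies in $\{z<0\}$. Set $B_R^+=B_R(x_0)\cap\{z>0\}$, $\bar u(z,y)=u(-z,y)$ and
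\[
T(\xi)=|\xi|^{p-2}(\xi\cdot e)\,\xi-\tfrac1p|\xi|^pe .
\]

\begin{lem}\label{refl}
Let $f$ be admissible, let $R>|x_0|$, and let $u>0$ be a $C^1$ solution of $-\Delta_pu=f(x,u)$ in $B_{4R}(x_0)\setminus\{0\}$. Put
\[
w(z,y)=\inf_{|s|\le z}u(s,y)\qquad\text{in }B_{4R}^+ .
\]
Then $w\in W^{1,p}_{loc}$, the distribution $\tau=\dv T(\nabla w)+f(x,w)w_z$ is a nonnegative measure, and
\[
\tau(B_R^+)\le\frac{C(N,p)}R\int_{B_{4R}(x_0)\setminus B_R(x_0)}\big(uf(x,u)+R^{-p}u^p\big).
\]
\end{lem}

\begin{proof}
\emph{Step 1: $-\Delta_pw\ge f(x,w)$.} In a strip $\ell/2<z<\ell$ we have
\[
w(z,y)=\inf_{0\le s\le\ell}\min\{u(z-s,y),\,u(s-z,y)\}.
\]
The points $(\pm(z-s),y)$ are not farther from the origin than $(z,y)$. So each function on the right is a supersolution of the equation, away from at most one point. Take a dense sequence of values of $s$ starting with $s=0$, and let $w_n$ be the minimum over the first $n$ of them. Then $0<w_n\le u$, and $w_n$ is a supersolution away from finitely many points, hence also across them. By Caccioppoli's inequality $(w_n)$ is bounded in $W^{1,p}_{loc}$. Moreover $w_n\downarrow w$ a.e., and a subsequence of the gradients converges a.e.\ by \cite{BM}. The inequality therefore passes to the limit.

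\emph{Step 2: $\tau\ge0$.} Let $0\le\chi\in C_c^\infty(B_{4R}^+)$ and $w^h(x)=w(x-h\chi(x)e)$ for small $h>0$. Since $w$ is nonincreasing in $z$, we have $w^h\ge w$. By convexity and Step 1,
\[
\frac1p\int\big(|\nabla w^h|^p-|\nabla w|^p\big)\ge\int|\nabla w|^{p-2}\nabla w\cdot\nabla(w^h-w)\ge\int f(x,w)(w^h-w).
\]
We change variables in the first term, divide by $h$ and let $h\to0$. This gives $-\int T(\nabla w)\cdot\nabla\chi\ge-\int f(x,w)w_z\chi$, as required. For $u$ the same argument works with $\chi$ of any sign, so $\dv T(\nabla u)+f(x,u)u_z=0$.

\emph{Step 3: there is no flux through $\{z=0\}$.} Set
\[
P=\int_w^uf(x,t)\,dt,\qquad X=T(\nabla w)-T(\nabla u)-Pe .
\]
As $f$ is nonincreasing in $z$ for $z>0$, we have $P_z\le f(x,u)u_z-f(x,w)w_z$ in distributions. Hence $\dv X\ge\tau$.

Let $\nabla u(0,y_0)=(\xi_z,\xi_y)$. We claim that $\nabla w\to(-|\xi_z|,\xi_y)$ as $(z,y)\to(0,y_0)$, outside a null set. If $\xi_z\ne0$, then $w$ coincides near this point with $u$ or with $\bar u$, whichever decreases in $z$. If $\xi_z=0$, then $w-\xi_y\cdot y$ is the infimum over $|t|\le1$ of the functions $u(tz,y)-\xi_y\cdot y$, whose Lipschitz constants near the point are arbitrarily small. This proves the claim.

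Since $T(\xi)\cdot e$ is even in $\xi_z$, it follows that $X\cdot e\to0$ locally uniformly as $z\to0$. Take a cut-off $\chi\in C_c^\infty(B_{3R}(x_0))$ equal to $1$ on $B_{2R}(x_0)$. Testing with $\chi$ times a cut-off of $\{z<\delta\}$ and letting $\delta\to0$, we get
\begin{equation}\label{flux}
\tau(B_R^+)\le-\int_{z>0}X\cdot\nabla\chi\le\frac CR\int_{B_{3R}^+\setminus B_{2R}^+}\big(|\nabla w|^p+|\nabla u|^p+uf(x,u)\big).
\end{equation}

\emph{Step 4.} Let $\eta$ be a cut-off, radial about $x_0$, supported in $\{R<|x-x_0|<4R\}$ and equal to $1$ on the last domain of integration. Put $g=\min\{u,\bar u\}$. The function $\eta^p(g-w)$ is nonnegative and vanishes on $\{z=0\}$, so it can be used as a test function in Step 1. By Young's inequality,
\[
\int_{z>0}\eta^p|\nabla w|^p\le C\int_{z>0}\big(\eta^p|\nabla g|^p+|\nabla\eta|^pg^p\big)\le C\int\big(\eta^p|\nabla u|^p+|\nabla\eta|^pu^p\big).
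\]
Testing the equation of $u$ with $\eta^pu$ gives $\int\eta^p|\nabla u|^p\le C\int(\eta^puf(x,u)+|\nabla\eta|^pu^p)$. We insert both bounds in \eqref{flux}.
\end{proof}

\subsection{A symmetry criterion}

\begin{prop}\label{rigid}
Let $S\ni0$ be closed and discrete. Let $v\in C^1(\R^N\setminus S)$ be positive, with infimum zero on every half-space. Suppose that $v$ is the limit in $C^1_{loc}(\R^N\setminus S)$ of positive $C^1$ solutions of $-\Delta_pu_j=f_j(x,u_j)$ in $B_{5R_j}\setminus\{0\}$, where $R_j\to\infty$ and the $f_j$ are admissible and locally uniformly bounded. If
\begin{equation}\label{small}
\frac1{R_j}\int_{B_{5R_j}\setminus B_{R_j/2}}\big(u_jf_j(x,u_j)+R_j^{-p}u_j^p\big)\to0,
\end{equation}
then $v$ is radial and nonincreasing about some point.
\end{prop}

\begin{proof}
Call $(a,b)$ a \emph{chord} if the segment $[a,b]$ avoids $S$, if $v(a)=v(b)<v$ in its interior, and if $\partial_ev(a)>0>\partial_ev(b)$, where $e=(b-a)/|b-a|$. Every pair $(a',b')$ close to a chord and with $v(a')=v(b')$ is again a chord. Write $\sigma_e\xi=\xi-2(\xi\cdot e)e$.

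\emph{Step 1: every chord satisfies}
\begin{equation}\label{LS}
\nabla v(b)=\sigma_e\nabla v(a).
\end{equation}
Suppose first that $|a|\ne|b|$, say $|a|<|b|$. We apply Lemma \ref{refl} to $u_j$, with $x_0=(a+b)/2$ and $R=R_j$. By the definition of a chord, $w_j=\min\{u_j,\bar u_j\}$ in a fixed neighbourhood of $b$ for large $j$. There $\nabla w_j$ converges boundedly a.e.\ to the gradient of $w=\min\{v,\bar v\}$, and $\tau_j\to0$ by \eqref{small}. Hence $\dv T(\nabla w)$ is a bounded function near $b$.

Let $\xi=\nabla v(b)$ and $\eta=\nabla\bar v(b)=\sigma_e\nabla v(a)$, and assume $\xi\ne\eta$. Then $\{v=\bar v\}$ is a $C^1$ hypersurface near $b$, with normal $\xi-\eta$ at $b$. The normal component of $T(\nabla w)$ cannot jump across it, so
\[
0=(T(\xi)-T(\eta))\cdot(\xi-\eta)=(\xi\cdot e)\,\mathcal D(\eta,\xi)+(\eta\cdot e)\,\mathcal D(\xi,\eta),
\]
where $\mathcal D(\eta,\xi)=\frac1p|\eta|^p-\frac1p|\xi|^p-|\xi|^{p-2}\xi\cdot(\eta-\xi)>0$. This is impossible, because $\xi\cdot e$ and $\eta\cdot e$ are both negative.

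By continuity, \eqref{LS} extends to limits of chords with $|a|\ne|b|$. In the remaining case $|a'|=|b'|$ for all nearby chords. Then $v$ is one and the same function of $|x|$ near $a$ and near $b$, and \eqref{LS} is clear.

\emph{Step 2: near the endpoint $b$ of a chord, $v$ is radial and decreasing about some point.} Fix $a'$ near $a$. By \eqref{LS}, $|\nabla v|=|\nabla v(a')|$ on the surface $\{v=v(a')\}$ near $b$. Thus $|\nabla v|$ is a function of $v$ near $b$, and the level surfaces there are parallel. Next let
\[
\Phi(x)=\frac{\nabla v(a)\cdot(x-a)}{|x-a|^2}.
\]
On $\{v=v(a)\}$ near $b$, \eqref{LS} reads $\nabla v(x)=|x-a|^2\nabla\Phi(x)$. So $\Phi$ is a positive constant on this surface, which is therefore part of a sphere through $a$. Since $e$ points out of that sphere at $b$, the assertion follows.

\emph{Step 3: every $b\notin S$ with $\nabla v(b)\ne0$ is an endpoint of a chord.} All but countably many rays from $b$ avoid $S$, and $v$ has infimum zero on the half-space $\{(x-b)\cdot\nabla v(b)>0\}$. So on one such ray $v$ starts by increasing, and returns to the value $v(b)$ at a first point $a$. By Sard's theorem on the segment $[a,b]$, there are chords contained in it that converge to $(a,b)$. Then \eqref{LS} holds for $(a,b)$, and shows that $(a,b)$ is itself a chord.

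\emph{Step 4.} Let $\mathcal O$ be a component of $\{x\notin S:\nabla v(x)\neq0\}$. The centre found in Step 2 is locally constant, so it is a fixed point $x_*$ throughout $\mathcal O$. Let $(r_1,r_2)$ be the range of $|x-x_*|$ on $\mathcal O$. In $\mathcal O$, $|\nabla v|$ is locally constant along spheres about $x_*$. Hence each such sphere that meets $\mathcal O$ and avoids $S$ lies in $\mathcal O$. By continuity $v=\phi(|x-x_*|)$ in the whole annulus, with $\phi'<0$.

Since $v$ is $p$-superharmonic, $r^{N-1}|\phi'|^{p-1}$ is nondecreasing. The gradient cannot then vanish on an outer boundary, so $r_2=\infty$. If $r_1>0$, then $\phi'(r_1)=0$. For $k>\phi(r_1)$ the supersolution $\min\{v,k\}$ has therefore no Riesz mass in $B_{r_1}(x_*)$. Having constant trace, it is constant in this ball, and so is $v$.
\end{proof}

\begin{cor}\label{cor}
Let $q_0<q<q_2$, and let $v$ be a solution in $\R^N\setminus S$, with $S\ni0$ closed and discrete. Suppose that $v$ is the limit in $C^1_{loc}(\R^N\setminus S)$ of solutions $u_j$ in $B_{r_j}\setminus\{0\}$ with exponents $q^j\to q$, where $r_j\to\infty$. If $\int_{B_{r_j}\setminus B_1}u_j^{q^j+1}=o(r_j)$, then $v$ is radial about some point.
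\end{cor}

\begin{proof}
The condition on half-spaces follows from \eqref{mass}. For each exponent we have $R^{-p}t^p\le t^{q+1}+R^{d-N}$ for all $t>0$. Since $d<1$, \eqref{small} holds with $R_j=r_j/5$.
\end{proof}

\section{Proof of the a priori estimates}\label{est}

In this section we fix $q>q_c$ with $\theta\le1$, so that $0<d<1$. We also consider nearby exponents. Put $K=2^{\alpha+1}\sup_rr^\alpha U_1(r)$. For a solution $u$ with exponent $q'$, and $\alpha'=p/(q'-p+1)$, we say that $(x,y)$ is a \emph{bad pair} if
\[
\min\{u(x),u(y)\}\,|x-y|^{\alpha'}\ge K .
\]
The functions $U_s(|\cdot-x_*|)$, $s\geq0$, have no bad pairs, because one of $x,y$ is at distance at least $|x-y|/2$ from $x_*$.

A sequence of solutions $u_j$ with exponents $q^j\to q$, defined in balls about $0$ whose radii tend to infinity, is \emph{tame} if no $u_j$ has a bad pair with $|x-y|\le2$. In that case, if $y_j$ is a maximum point of $u_j$ on a closed unit ball, then
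\begin{equation}\label{one}
u_j(x)\le K|x-y_j|^{-\alpha_j}\quad\text{on that ball.}
\end{equation}
Since $d>0$, the functions $u_j^{q^j+1}$ are locally equi-integrable.

The next lemma shows that a concentration point cannot disappear in the limit. The choice of a crossing radius in its proof is similar to the one used for removability in \cite{XY}.

\begin{lem}\label{compact}
A tame sequence has a subsequence that converges locally uniformly, as maps into $[0,\infty]$, to a continuous function $v$. The set $S=\{v=\infty\}$ is discrete, and the convergence is $C^1_{loc}$ outside $S$. Either $v\equiv0$, or $v$ is a solution in $\R^N\setminus S$.
\end{lem}

\begin{proof}
Cover $\R^N$ by a locally finite family of unit balls. By \eqref{one} and a diagonal argument, $u_j\to v$ in $C^1_{loc}$ outside a closed discrete set $S$, and $v\equiv0$ or $v>0$. For $y\in S$ let $y_j$ be a maximum point of $u_j$ on $\overline B_1(y)$. We extract again, and discard from $S$ the points near which the sequence is bounded. By \eqref{one}, we may then assume that $y_j\to y$ and $u_j(y_j)\to\infty$ for each $y\in S$.

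We claim that $v$ is unbounded near such a point $y$. Set
\[
M_j(r)=r^{\alpha_j}\max_{\partial B_r(y_j)}u_j,\qquad s_j=u_j(y_j)^{-1/\alpha_j}.
\]
The gradient estimate at scale $s_j$ gives $c>0$ and $\eps\in(0,\Lambda)$ with $M_j(cs_j)>\eps$. Suppose that $v$ is bounded near $y$. Then there is a small $r_0$ such that, for each $r'\in(0,r_0)$, we have $M_j<\eps$ on $[r',r_0]$ for large $j$. So the largest $r_j\le r_0$ with $M_j(r_j)=\eps$ tends to zero. By \eqref{one}, a subsequence of $r_j^{\alpha_j}u_j(y_j+r_jx)$ converges to a positive solution $\tilde v$ of \eqref{LE}, with $\tilde v\le\eps|x|^{-\alpha}$ for $|x|\ge1$. Since $d<1$, Corollary \ref{cor}, applied to the constant sequence, shows that $\tilde v$ is radial about some point. This contradicts \eqref{slow} and proves the claim.

Near $y$ we have $v\le K|x-y|^{-\alpha}$, so the Harnack inequality holds uniformly on small spheres about $y$. Hence $\min_{\partial B_r(y)}v\to\infty$ along a sequence $r\to0$. The minimum principle for $u_j$ in $B_r(y)$ now shows that $v\to\infty$ at $y$, and that the convergence is locally uniform with values in $[0,\infty]$.
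\end{proof}

Let $\mathcal V$ be the set of all limits of tame sequences. It is translation invariant. By Lemma \ref{compact} and a diagonal argument, it is compact for the same convergence. By \eqref{one}, the integral of $v^{q+1}$ over unit balls is bounded uniformly for $v\in\mathcal V$. We shall use the following property:
\begin{equation}\label{P}
\begin{gathered}
\text{if } v_k\in\mathcal V,\quad v_k\to v\not\equiv0,\quad r_k\to\infty\quad\text{and}\quad \int_{B_{r_k}}v_k^{q+1}=o(r_k),\\
\text{then } v=U_s(|\cdot-x_*|)\ \text{ for some } s\ge0,\ x_*\in\R^N.
\end{gathered}
\end{equation}
To see this, replace each $v_k$ by a sufficiently late term of a tame sequence converging to it. By equi-integrability this changes the integral over $B_{r_k}$ by at most $1$. Then apply Corollary \ref{cor}.

\begin{prop}\label{liouville}
Every nonzero $v\in\mathcal V$ has the form $U_s(|\cdot-x_*|)$.
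\end{prop}

\begin{proof}
By \eqref{P} it suffices to prove that $\int_{B_R}v^{q+1}=o(R)$. Fix $\eps\in(0,1)$, and let $E$ be a maximal $1$-separated subset of $\{v\ge\eps\}$. By compactness of $\mathcal V$, $\int_{B_{1/2}(x)}v^q\ge c_\eps>0$ for $x\in E$. Hence, for every $x\in\R^N$ and $r\ge1$,
\begin{align}
\#(E\cap B_r(x))&\le C_\eps\int_{B_{r+1}(x)}v^q\le C_\eps r^\theta,\label{count}\\
\int_{B_r(x)}v^{q+1}&\le\eps\int_{B_r(x)}v^q+C\,\#(E\cap B_{r+1}(x)).\label{split}
\end{align}
In view of \eqref{split} and \eqref{mass}, we only need $\#(E\cap B_R)=o(R)$ for each $\eps$. For $\theta<1$ this is \eqref{count}.

Let $\theta=1$, that is, $\alpha q=N-1$. Consider the functions $U=U_s(|\cdot-x_*|)$ with $U(0)\ge\eps$. By \eqref{slow} they satisfy $s+|x_*|\le C_\eps$. So there are $c_1,\rho>0$, depending on $\eps$, such that for all of them
\[
\{U\ge\eps/2\}\subset B_\rho,\qquad \int_{B_M}U^q\ge2c_1M\quad\text{for every }M\ge1 .
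\]
Let $C_1$ bound the cardinality of $1$-separated subsets of $B_\rho$, and fix $M\ge1$. We claim that, for some integer $k$, every $x\in E$ satisfies one of the following:
\begin{enumerate}
\item[(I)] $\#(E\cap B_{2M}(x))\le C_1$ and $\int_{B_M(x)}v^q\ge c_1M$;
\item[(II)] $\int_{B_r(x)}v^{q+1}\ge r/k$ for all $r\ge k$.
\end{enumerate}
Otherwise, for each $k$ some $x_k\in E$ violates both. By \eqref{P}, a subsequence of $v(x_k+\cdot)$ converges to a function $U$ as above. Then $x_k$ satisfies (I) for large $k$, a contradiction.

The balls $B_M(x)$ centred at points of type (I) overlap at most $C_1$ times. By \eqref{mass}, the number of these points in $B_R$ is at most $C_\eps(R+M)/M$, with $C_\eps$ independent of $M$.

Let $n$ be the number of points of type (II) in $B_R$, and let $G_r$ be the union of the balls of radius $r$ about them. Below, $c>0$ is independent of $r$ and $R$. By (II), \eqref{split} and \eqref{count}, each of these points satisfies $\int_{B_r(x)}v^q\ge cr$ for $r\ge k+2$. Since $(p-1)\alpha=N-p-1$, the first inequality in \eqref{mass} gives $v\ge cr^{-\alpha}$, that is $v^q\ge cr^{1-N}$, on $G_r$. Therefore
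\[
v^q\ge c\int_{k+2}^Rr^{-N}\mathbf 1_{G_r}\,dr\qquad\text{in }\R^N .
\]
By \eqref{count} the balls forming $G_r$ overlap at most $C_\eps r$ times, so $|G_r|\ge cnr^{N-1}$. Integrating over $B_{2R}$ and using \eqref{mass}, we find
\[
cn\log\frac R{k+2}\le CR .
\]
Thus $n=o(R)$, and $\limsup_{R\to\infty}\#(E\cap B_R)/R\le C_\eps/M$. As $M$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
We claim that there is $\delta>0$ such that no solution in $B_4$ with exponent $q'\in(q-\delta,q+\delta)$ has a bad pair in $B_2$ with $|x-y|\le\delta$.

Otherwise we take counterexamples $u_j$ with $\delta=1/j$. The bad pairs of $u_j$ in $\overline B_3$ form a compact set disjoint from the diagonal. Choose one, $(x_j,y_j)$, that maximizes
\[
\frac{3-\max\{|x|,|y|\}}{|x-y|},
\]
and call $\rho_j$ the numerator and $5\ell_j$ the denominator at this pair. Then $\rho_j/\ell_j\to\infty$, and every bad pair in $B_{\rho_j/2}(x_j)$ has $|x-y|\ge5\ell_j/2$. Hence the sequence $\ell_j^{\alpha_j}u_j(x_j+\ell_jx)$ is tame. Each of its terms has a bad pair formed by $0$ and a point of $\partial B_5$, and so does any limit $v\in\mathcal V$. This contradicts Proposition \ref{liouville} and proves the claim.

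We may take $\delta<1$ so small that $(q-\delta,q+\delta)\subset(q_c,q_2)$. Cover $B_1$ by finitely many closed balls of diameter $\delta$ contained in $B_2$, and let $F$ consist of one maximum point of $u$ in each. Then $u\le K\dist(\cdot,F)^{-\alpha'}$ in $B_1$. The integral bound follows, since $\alpha'(q'+1)<N$.

This proves the estimates in a neighbourhood of every $q>q_c$ with $\theta\le1$. If $p\ge N-1$, all $q>q_c$ are covered. If $N/2<p<N-1$, we set $\bar q=q_1+\delta$, with the $\delta$ obtained for $q=q_1$.
\end{proof}

\section{Construction of nonradial solutions}\label{nonrad}

Let $p<N/2$, so that $q_1<q_c$. We set $\gamma=\frac{N-p}{p-1}$ and $\gamma'=\frac{N-1-p}{p-1}$, and write $x=(x_1,x')$. Let $W\approx(1+|x|)^{-\gamma}$ be the Aubin-Talenti bubble centred at $0$ with $W(0)=1$.

\subsection{Periodic solutions}
We prescribe a large period $L$ and treat the exponent as an unknown. Fix $m\in(q_1,q_c)$ and $\kappa\in(m/q_c,1)$. Then
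\begin{equation}\label{m}
\gamma'm>N-1,\qquad \gamma m>N .
\end{equation}
The exponent $q$ varies in $I=[q_c-\delta,q_c+\delta]$, where $\delta\le q_c-m/\kappa$ will be chosen later. Constants do not depend on $\delta$ or on $L\ge1$. Put
\[
\rho(x)=\dist(x,L\Z e_1),\qquad \omega_L=(1+\rho)^{-\gamma}(1+\rho/L)^{\frac1{p-1}},\qquad \Psi_L=A\omega_L^\kappa .
\]
We allow $L=\infty$, with $\rho=|x|$, and fix $A$ so that $2W\le\Psi_\infty$. Note that $\omega_L\le(1+\rho)^{-\gamma'}$ and $\Psi_L^q\le C\omega_L^m$.

\begin{lem}\label{green}
Let $h$ be $L$-periodic in $x_1$, with $0\le h\le\Psi_L^q$. There is a unique $L$-periodic $C^1$ solution $G=G[h]$ of $-\Delta_pG=h$ that tends to $0$ as $|x'|\to\infty$. It satisfies $0\le G\le C_1\omega_L$ and $|\nabla G|\le C_1$.
\end{lem}

\begin{proof}
The periodic solutions in $\{|x'|<R\}$ with zero boundary values increase with $R$. They lie below the decaying radial solution in $\R^{N-1}$ with source $C(1+|x'|)^{-\gamma'm}$. This gives existence, and uniqueness follows from the comparison principle.

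By \eqref{m}, the integral of $\omega_L^m$ over a slab of width $L$ is at most $C+CL^{N-\gamma m}\le C$. So
\[
\int_{B_r(x)}\omega_L^m\le C(1+r/L).
\]
Let $r_0=(1+\rho(x))/2$. For $r\le r_0$ the right side can be replaced by $C(r/r_0)^N(1+r_0/L)$, because $\omega_L\approx\omega_L(x)$ on $B_{r_0}(x)$. Inserting these bounds in \eqref{wolff} yields $G\le C\omega_L$. The gradient bound is an interior estimate.
\end{proof}

Fix $R_0\ge1$ so that $C_1\omega_L<\Psi_L$ on $\{\rho\ge R_0\}$ for all $L\in[1,\infty]$. It will be enlarged once in the next proof, independently of $\delta$.

\begin{lem}\label{sign}
Let $\delta$ be small, $q\in I$ and $c\in\R$. Let $v\in C^1(\R^N)$ be even, with
\[
-\Delta_pv=\min\{v_+,\Psi_\infty\}^q,\qquad v(0)=1,\qquad 0\le v-c\le C_1\omega_\infty .
\]
If $q=q_c$, then $v=W$. If $q\ne q_c$, then $c\,(q-q_c)>0$.
\end{lem}

\begin{proof}
The function $v-c$ is positive and solves an equation with the admissible source $f(x,t)=\min\{(t+c)_+,\Psi_\infty(x)\}^q$. Its decay gives \eqref{small} for the constant sequence. By Proposition \ref{rigid}, $v$ is radial, and the centre is $0$ because $v$ is even.

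As long as $0<v<\Psi_\infty$, $v$ is thus the solution of the radial initial value problem for $-\Delta_pv=v^q$ with $v(0)=1$. For $q=q_c$ this gives $v=W$. By continuous dependence, $v<\Psi_\infty$ on $[0,R_0]$ if $\delta$ is small in terms of $R_0$.

Suppose $q>q_c$ and $c\le0$. Then $v\le C_1\omega_\infty$, so $v<\Psi_\infty$ everywhere and $v=U_1$. This contradicts \eqref{slow}, since $\alpha<\gamma$.

Suppose $q<q_c$ and $c\ge0$. Then $v>0$. Since there are no entire solutions \cite{SZ}, there is a first radius $r>R_0$ at which $v=\Psi_\infty$. The Pohozaev identity in $B_r$ and $q<q_c$ give
\[
\frac{N-p}p\,r^{N-1}|v'|^{p-1}v\le r^N\big(|v'|^p+v^{q+1}\big).
\]
Moreover $r^{N-1}|v'|^{p-1}=\int_0^rs^{N-1}v^q\,ds\approx1$, by \eqref{m} and because $v\ge1/2$ in a fixed ball. Hence
\[
\frac{N-p}p\le C\Big(\frac{r^{-\gamma}}{\Psi_\infty(r)}+r^N\Psi_\infty(r)^q\Big)\le C\big(R_0^{-(1-\kappa)\gamma}+R_0^{N-\gamma m}\big),
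\]
which is false if $R_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(a)]
Let $\mathcal K$ be the set of even functions on $\R^N$ with $v(0)=1$ and Lipschitz constant at most $C_1$. It is convex, and compact for the norm $\sup(1+|x|)^{-2}|v|$. Given $L$ and $(v,q)\in\mathcal K\times I$, let $h$ be the periodic extension of $\min\{v_+,\Psi_L\}^q$ from $\{|x_1|<L/2\}$. Set
\[
c=1-G[h](0),\qquad \Phi_L(v,q)=\big(G[h]+c,\ \pi(q-c)\big),
\]
where $\pi$ is the nearest point projection onto $I$. By Lemma \ref{green}, $\Phi_L$ maps $\mathcal K\times I$ into itself. By the interior estimates and uniqueness, it is jointly continuous in $(L,v,q)$. At a fixed point $v$ is periodic and $c\,(q-q_c)\le0$; moreover $c=0$ if $q$ is interior to $I$.

A sequence of fixed points with $L\to\infty$ has a subsequence converging to a triple $(v,q,c)$ as in Lemma \ref{sign}. The limit must therefore have $q=q_c$ and $v=W$. So there is $L_0$ such that, for $L\ge L_0$, every fixed point has $c=0$ and satisfies $v<\Psi_L$ on $\{\rho\le R_0\}$. Elsewhere $v=G[h]\le C_1\omega_L<\Psi_L$. Thus $v$ is a positive periodic solution of $-\Delta_pv=v^q$ in $\R^N$ that decays in $x'$. It is not a bubble, so $q>q_c$ by \cite{SZ,Zh}.

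By compactness, all fixed points of $\Phi_{L_0}$ have exponent at least $q_c+\eps_0$, for some $\eps_0>0$. Given $q'\in(q_c,q_c+\eps_0)$, choose $L_1>L_0$ such that all fixed points of $\Phi_{L_1}$ have exponent less than $q'$. By the parametric form of Schauder's theorem \cite{Bw}, the fixed points in $[L_0,L_1]\times\mathcal K\times I$ contain a connected set that meets both $L=L_0$ and $L=L_1$. On this set the exponent takes the value $q'$.
\end{proof}

\subsection{A nonradial singular solution}
Now $p=2$, $N\ge5$ and $q=q_c+\eps$. For small $\eps$ we have $q\le5/2$, $1<\alpha<N-3$ and $0<d<1$. We place a chain of bubbles far from the singularity of $U_0$, and let it bend. Two standard linear facts are needed.

(L1) Let $Z_0=y\cdot\nabla W+\frac{N-2}2W$ and $Z_i=\partial_iW$, and let $\zeta\not\equiv0$ be a radial cut-off. If $|h|\le(1+|y|)^{-N-1/2}$, there are unique $\phi=O(W)$ and $c_0,\dots,c_N$ with
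\[
-\Delta\phi-q_cW^{q_c-1}\phi=h+\sum_ic_i\zeta Z_i,\qquad \int\zeta Z_i\phi=0\quad(0\le i\le N).
\]
Moreover $|\phi|+(1+|y|)|\nabla\phi|\le CW$. This is the Fredholm alternative, since the $Z_i$ span the kernel \cite{Rey}.

(L2) On $\R\times\mathbb S^{N-1}$ let $\mathcal P=\partial_t^2+d\,\partial_t+\Delta_{\mathbb S}+2\theta$. Since $d>0$ and $2\theta=N-2+d\in(0,N-1)$, none of the polynomials $X^2+dX+2\theta-j(j+N-2)$, $j=0,1,\dots$, has a root on the imaginary axis. Hence $\mathcal P$ has an exponentially decaying Green function (see \cite{LM}). So for bounded $h$ the equation $\mathcal P\psi=h$ has a unique bounded solution, and
\[
\|\psi\|_{C^{0,1/2}}\le C_\eps\sup_t\|h\|_{L^N((t,t+1)\times\mathbb S^{N-1})}.
\]

\begin{proof}[Proof of Theorem \ref{counter}(b)]
Define $L$ by $\eps L^{N-2}=\ell_N$, where the constant $\ell_N>0$ is fixed in Step 3. We shall choose $\delta\le1/4$, $\eps$ and $\eta\le1/2$ small, and $D$ large, in this order. Constants without subscripts depend only on $N$.

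\emph{Step 1: the unknowns.} They are:
\begin{itemize}
\item $\mathbf t=(a_k,g_k)_{k\in\Z}\in\ell^\infty(\Z;\R\times\R^N)$, with $\|\mathbf t\|\le\delta$;
\item $\phi_k\in C^1(\R^N)$, $k\in\Z$, with $|\phi_k|+(1+|y|)|\nabla\phi_k|\le W/L$;
\item $\psi\in C(\R\times\mathbb S^{N-1})$, with $|\psi|\le\eta$.
\end{itemize}
Put $\xi_0=De_2$, $\xi_{k+1}=\xi_k+L(e_1+g_k)$ and $\lambda_k=e^{2a_k/(N-2)}$, and define
\[
w_k(x)=e^{-a_k}(W+\phi_k)\Big(\frac{x-\xi_k}{\lambda_k}\Big),\qquad w=\sum_kw_k,\qquad V=U_0\Big(1+\psi\big(\log|x|,\tfrac x{|x|}\big)\Big),
\]
\[
M=\frac{w^q}{\sum_kw_k^q},\qquad Q=\frac{(V+w)^q}{V^q+w^q}.
\]
With $Z_{ki}=(\zeta Z_i)((x-\xi_k)/\lambda_k)$, we look for a solution of
\begin{equation}\label{system}
-\Delta w_k=QMw_k^q+\sum_ic_{ki}Z_{ki}\quad\text{in }\R^N,\qquad -\Delta V=QV^q\quad\text{in }\R^N\setminus\{0\}.
\end{equation}
If all the $c_{ki}$ vanish, then $u=V+w$ solves \eqref{LE}.

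Let $r_k=1+|x-\xi_k|$ and $r=\min_kr_k$. The points $\xi_k$ lie on a Lipschitz graph over the $x_1$-axis. We have $|\xi_j-\xi_k|\approx L|j-k|$ and $|\xi_k|\approx D+|k|L$, and $\sum_kr_k^{-s}\approx r^{-s}(1+r/L)$ for each $s>1$. In particular
\[
w\approx r^{2-N}(1+r/L),\qquad |\nabla w|\le Cw/r .
\]

\emph{Step 2: the equations \eqref{system}.} We have $1\le M\le C(1+r/L)^{q-1}$. Where $r_k\le L/4$ we also have $M\le(w/w_k)^q\le1+C(r_k/L)^{N-2}$. Next,
\begin{equation}\label{Q}
0\le Q-1\le C\min\{V/w,\,w/V\},
\end{equation}
and $V/w\le CD^{-\alpha}L^{N-2}$ where $r_k\le L$. For large $D$ these bounds give
\begin{equation}\label{QM}
0\le QM-1\le C(r_k/L)^{3/2}\qquad\text{for all $x\ne0$ and all }k .
\end{equation}
Let $W_k$ be the function $w_k$ with $\phi_k=0$. By \eqref{QM} and Taylor's formula,
\[
h_k:=QMw_k^q-W_k^{q_c}-q_cW_k^{q_c-1}(w_k-W_k)
\]
satisfies
\[
|h_k|\le C\big(L^{-3/2}+\eps+L^{-2}\big)r_k^{-N-1/2}\le CL^{-3/2}r_k^{-N-1/2}.
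\]
After rescaling, the first equation in \eqref{system} is the equation in (L1) with source $h_k$. Let $\hat\phi_k$ be the solution given by (L1). For small $\eps$ it obeys the bound imposed on $\phi_k$.

Since $\Lambda^{q-1}=\alpha\theta$, the second equation in \eqref{system} reads
\[
\mathcal P\psi=-\alpha\theta\big[Q(1+\psi)^q-1-q\psi\big].
\]
Let $\hat\psi$ be the solution given by (L2) for this right side, which is bounded by $C\eta^2+C(Q-1)$. For small $\sigma$, the set $\{r<\sigma|x|\}$ fills at most a fraction $C\sigma^{N-1}$ of any annulus $\{R<|x|<eR\}$. Outside this set $r\ge c\sigma(|x|+D)$, so that $w/V\le C_\sigma D^{\alpha+3-N}$. By \eqref{Q}, the norm of $Q-1$ in (L2) tends to zero as $D\to\infty$, uniformly in the unknowns. Thus $|\hat\psi|\le\eta$ for small $\eta$ and large $D$.

Finally, $w^q=\sum_kMw_k^q\le C\sum_kr_k^{-N-1/2}$ by \eqref{QM}. Together with \eqref{Q} this gives
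\begin{equation}\label{back}
\int_{\R^N}(Q-1)w^{q+1}\le C\sum_k\int_{\R^N}|x|^{-\alpha}r_k^{-N-1/2}\le C\sum_k|\xi_k|^{-\alpha}\le CD^{1-\alpha}\le L^{-N}
\end{equation}
for large $D$.

\emph{Step 3: the balancing conditions.} Let $B^k=B_{L/4}(\xi_k)$ and $z_k=\frac12(\xi_k+\xi_{k+1})\cdot e_1$. Set
\[
Y_k=(x-\xi_k)\cdot\nabla w+\tfrac{N-2}2w,\qquad \mathbf T=\Big(\frac{|\nabla w|^2}2-\frac{w^{q+1}}{q+1}\Big)\mathrm{Id}-\nabla w\otimes\nabla w,
\]
and
\begin{align*}
\mathcal I_k&=\int_{\partial B^k}\Big((x-\xi_k)\cdot\mathbf T\nu-\tfrac{N-2}2w\,\partial_\nu w\Big)-\frac{(N-2)\eps}{2(q+1)}\int_{B^k}w^{q+1}-\int_{B^k}(Q-1)w^qY_k,\\
\mathcal J_k&=\int_{\{x_1=z_k\}}\mathbf Te_1-\int_{\{x_1<z_k\}}(Q-1)w^q\nabla w .
\end{align*}
When \eqref{system} holds, the identity $\dv\mathbf T=-(\Delta w+w^q)\nabla w$ and the Pohozaev identity give
\begin{equation}\label{mult}
\mathcal I_k=\sum_ic_{ki}\int Z_{ki}Y_k,\qquad \mathcal J_k-\mathcal J_{k-1}=\sum_ic_{ki}\int Z_{ki}\nabla w .
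\end{equation}

We now expand $\mathcal I_k$ and $\mathcal J_k$ for arbitrary unknowns. Let
\[
\Gamma=\sum_jm_j|x-\xi_j|^{2-N},\qquad m_j=e^{a_j}\lim_{y\to\infty}|y|^{N-2}W(y).
\]
Where $r\ge L/4$ we have $|w-\Gamma|+r|\nabla(w-\Gamma)|\le Cw/L$. In the two surface integrals we may therefore replace $w$ by $\Gamma$ and drop $w^{q+1}$. The errors are $O(L^{1-N})$ and $O(L^{-N})$, respectively.

For $\Gamma$, the first surface integral does not depend on the radius of the sphere. Shrinking the sphere, we find the value
\[
\tfrac12(N-2)^2|\mathbb S^{N-1}|\sum_{j\ne k}m_jm_k|\xi_j-\xi_k|^{2-N}.
\]
The second is an absolutely convergent sum over pairs of poles. By the divergence theorem, poles on the same side of the hyperplane contribute nothing, and the total is
\[
(N-2)^2|\mathbb S^{N-1}|\sum_{i\le k<j}m_im_j\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^N}.
\]
Furthermore $\int_{B^k}w^{q+1}\to\int W^{q_c+1}$ as $\eps\to0$, and the terms containing $Q-1$ are $O(L^{-N})$ by \eqref{back}. With $X_{ij}=(\xi_j-\xi_i)/L$, define $\mathcal N(\mathbf t)=(I_k,J_k)_{k\in\Z}$ by
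\[
I_k=\sum_{j\ne k}e^{a_j+a_k}|X_{kj}|^{2-N},\qquad J_k=(2-N)\sum_{i\le k<j}e^{a_i+a_j}\frac{X_{ij}}{|X_{ij}|^N}.
\]
We have shown that, for positive dimensional constants $A_1,A_2,A_3$,
\[
L^{N-2}\mathcal I_k=A_1I_k-A_2\ell_N+o(1),\qquad L^{N-1}\mathcal J_k=-A_3J_k+o(1).
\]
Here $o(1)\to0$ as $\eps\to0$, uniformly in $k$ and in the unknowns. The values $I_k(0)$ and $J_k(0)$ do not depend on $k$. We choose $\ell_N=A_1I_0(0)/A_2$. Then, in $\ell^\infty$,
\begin{equation}\label{R}
\mathcal R:=\Big(\frac{L^{N-2}\mathcal I_k}{A_1},\ -\frac{L^{N-1}\mathcal J_k}{A_3}-J_0(0)\Big)_{k\in\Z}=\mathcal N(\mathbf t)-\mathcal N(0)+o(1).
\end{equation}

\emph{Step 4: the straight chain is nondegenerate.} For $i<j$ we have $X_{ij}=(j-i)(e_1+\bar g_{ij})$, where $\bar g_{ij}$ is the mean of $g_i,\dots,g_{j-1}$. Since $\sum_nn^{2-N}<\infty$, it follows that
\[
\mathcal N(\mathbf t)-\mathcal N(0)=\mathcal A\mathbf t+O(\|\mathbf t\|^2),
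\]
where $\mathcal A$ is the convolution with a summable matrix kernel. Term by term, $\mathcal N$ is the gradient of $\sum_{i<j}e^{a_i+a_j}|X_{ij}|^{2-N}$. Hence $\mathcal A$ is symmetric on $\ell^2$, with quadratic form
\[
\sum_{i<j}(j-i)^{2-N}\Big[\big(a_i+a_j-(N-2)\bar g_{ij}^{\,1}\big)^2+(N-2)(\bar g_{ij}^{\,1})^2-(N-2)|\bar g_{ij}'|^2\Big],
\]
where $g=(g^1,g')$. The variables $(a,g^1)$ and $g'$ decouple. The terms with $j=i+1$ show that the form is uniformly negative in $g'$. It is uniformly positive in $(a,g^1)$. Indeed, the terms with $j-i\le2$ control the $\ell^2$ norms of $g_i^1$, $a_i+a_{i+1}$ and $a_i+a_{i+2}$, and
\[
2a_i=(a_i+a_{i+1})+(a_i+a_{i+2})-(a_{i+1}+a_{i+2}).
\]
So $\mathcal A$ is invertible on $\ell^2$. By Wiener's lemma $\mathcal A^{-1}$ has a summable kernel, and is thus bounded on $\ell^\infty$. By \eqref{R}, $\hat{\mathbf t}=\mathbf t-\mathcal A^{-1}\mathcal R$ satisfies $\|\hat{\mathbf t}\|\le C\delta^2+o(1)\le\delta$, once $\delta$ and then $\eps$ are small.

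\emph{Step 5: conclusion.} We give the set of unknowns the product topology, with coordinatewise convergence for $\mathbf t$, $C^1_{loc}$ convergence for each $\phi_k$, and local uniform convergence for $\psi$. It is a closed convex subset of a Fr\'echet space, and
\[
(\mathbf t,(\phi_k),\psi)\mapsto(\hat{\mathbf t},(\hat\phi_k),\hat\psi)
\]
maps it into itself. The image is relatively compact by elliptic estimates. The map is continuous by dominated convergence, the uniqueness in (L1) and (L2), and the summability of the kernel of $\mathcal A^{-1}$. The Schauder-Tychonoff theorem provides a fixed point.

At this point \eqref{system} holds and $\mathcal R=0$, so the left sides of \eqref{mult} vanish. On the support of $Z_{ki}$ we have $w-W_k=o(1)$ in $C^1$. For each $k$, \eqref{mult} is therefore a homogeneous linear system for the $c_{ki}$ whose matrix is close to an invertible diagonal one. Hence all the $c_{ki}$ vanish, and $u=V+w$ solves \eqref{LE}.

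Since $U_0/2\le V\le 2U_0$ and $0<w\le C$, the singularity is non-removable and $u$ is bounded outside $B_1$. It is not radial, because $u(\xi_k)\ge c$ for all $k$, while $u\to0$ along the $x_3$-axis. Finally, the integral of $w^{q+1}\le Cr^{(3-N)(q+1)}$ over the hyperplanes $\{x_1=z\}$ is bounded uniformly in $z$, and $\int_{B_R}V^{q+1}\le CR^d$. Thus $\int_{B_R}u^{q+1}=O(R)$.
\end{proof}

\section{Radial symmetry of the solutions}\label{sym}

\begin{proof}[Proof of Theorem \ref{criterion}]
Sufficiency is Corollary \ref{cor} with $u_j=u$. Conversely, a radial $p$-superharmonic function in $\R^N$ is nonincreasing. So \eqref{mass} gives $u\le C|x|^{-\alpha}$ for large $|x|$, and $\int_{B_R\setminus B_1}u^{q+1}=o(R)$ because $d<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In both cases $q<q_2$, and
\[
\int_{B_{2R}\setminus B_R}u^{q+1}\le CR^d\qquad\text{for all }R>0 .
\]
In case (i) this follows from Theorem \ref{apriori}, by scaling and covering. In case (ii) it follows from the universal bound $u\le C|x|^{-\alpha}$ of \cite[Theorem IV]{SZ}. Since $d<1$, Theorem \ref{criterion} shows that $u$ is radial about some point $x_*$. Its profile is one of those recalled in Section \ref{prelim}. If the profile is singular, then $x_*=0$, because $u$ is locally bounded elsewhere. If it is regular, then we are in case (i), $u=U_s(|\cdot-x_*|)$ with $s>0$, and the singularity is removable.
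\end{proof}

\end{document}
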